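\documentclass[11pt, oneside]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sing}{\mathcal{S}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Lo}{\mathsf{L}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\tr}{\operatorname{tr}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}{Question}
\newtheorem{claim}{Claim}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Sharp thresholds for smoothing $L^\infty$ metrics]{Sharp thresholds for smoothing $L^\infty$ Riemannian metrics with nonnegative scalar curvature}
\author{Claude}
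\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $g$ be an $L^\infty$ metric on $\R^3$ which is smooth and has nonnegative scalar curvature off a closed set of zero $2/3$-dimensional Hausdorff measure. We prove that $g$ is the limit, locally smoothly off this set, of a smooth family of complete metrics of positive scalar curvature. No closeness to the Euclidean metric $\delta$ is assumed, and the exponent $2/3$ is optimal. In every dimension $n\geq3$, we show that the Ricci-DeTurck flow gives an approximation with nonnegative scalar curvature if the singular set has Hausdorff codimension $\alpha>2$ and $\|g-\delta\|_{L^\infty}\leq c(n)(\alpha-2)$. The linear dependence on $\alpha-2$ is also optimal.
\end{abstract}
\maketitle

\section{Introduction}

A metric whose scalar curvature is nonnegative off a small set may still hide negative curvature on that set. A strong way to rule this out is to approximate the metric by smooth ones whose scalar curvature is nonnegative everywhere. Burkhardt-Guim \cite[Theorems 1.1 and 1.2]{BG} constructed such approximations on $\R^n$ by Ricci-DeTurck flow, under two assumptions. The singular set must have finite $(n-\alpha)$-dimensional Minkowski content for some $\alpha>2$, and the metric must lie within a small distance $\bar\varepsilon(\alpha,n)$ of the Euclidean metric in $L^\infty$. (See Lee -- Tam \cite{LT} for continuous metrics on closed manifolds.) She asked whether the conclusion can fail in codimension two, whether Hausdorff dimension can replace Minkowski content, and whether closeness is needed \cite[Questions 1--3]{BG}. Cecchini -- Frenck -- Zeidler \cite{CFZ} showed that it is needed in certain dimensions $n\geq8$, even for one singular point.

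Without closeness, Li -- Mantoulidis \cite{LM} desingularized metrics with finitely many singular points in dimension three, and Kazaras \cite{Ka} treated points and circles in dimension four, allowing the topology to change. For larger singular sets, recent work gives consequences of nonnegative scalar curvature rather than smooth approximations. When the singular set has dimension less than $n-3+2/n$, in various senses, Khuri -- Wang -- Wang \cite{KWW} prove that the mass is nonnegative, and Wang -- Wang -- Xie \cite{WWX} and Bi -- Zhu \cite{BZ} obstruct positive scalar curvature on tori and on enlargeable manifolds.

Here we remove the closeness assumption in dimension three, up to the optimal dimension of the singular set, and we find the optimal order of $\bar\varepsilon(\alpha,n)$ as $\alpha\searrow2$ for every $n$. We write $R(g)$ for scalar curvature, $\delta$ for the Euclidean metric, and $\Ha^s$ and $\dim_{\Ha}$ for Hausdorff measure and dimension. Our main result is:

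\begin{theorem}\label{thm:main}
Let $g$ be a measurable Riemannian metric on $\R^3$ with $\Lambda^{-1}\delta\leq g\leq\Lambda\delta$, where $\Lambda<\infty$ is arbitrary. Let $\Sing\subset\R^3$ be a closed set with $\Ha^{2/3}(\Sing)=0$, and assume that $g$ is smooth with $R(g)\geq0$ on $\R^3\setminus\Sing$. Then there is a smooth family $(g_t)_{t>0}$ of complete Riemannian metrics on $\R^3$ with
\[
R(g_t)>0\ \text{ for all }t>0\qquad\text{and}\qquad g_t\xrightarrow[t\searrow0]{C^\infty_\loc(\R^3\setminus\Sing)}g.
\]
\end{theorem}

In particular, for $n=3$ and $\alpha>7/3$, the conclusion of \cite[Theorem 1.1]{BG} holds for all uniformly bilipschitz metrics. We deduce Theorem \ref{thm:main} from a local statement, valid on any three-manifold:

\begin{theorem}\label{thm:local}
Let $M$ be a smooth three-manifold without boundary, and let $g$ be a measurable metric on $M$ that is locally bilipschitz to a smooth one. Assume that $g$ is smooth with $R(g)>0$ off a closed set $\Sing$ with $\Ha^{2/3}(\Sing)=0$. Let $(U_t)_{t>0}$ be any open neighborhoods of $\Sing$ with $U_s\subset U_t$ for $s<t$. Then there is a smooth family $(g_t)_{t>0}$ of metrics on $M$ with $R(g_t)>0$ on $M$ and $g_t=g$ on $M\setminus U_t$.
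\end{theorem}

In general dimensions we prove the following, which answers \cite[Question 2]{BG} affirmatively:

\begin{theorem}\label{thm:flow}
For each $n\geq3$ there is $c(n)>0$ with the following property. Let $2<\alpha\leq n$, and let $\Sing\subset\R^n$ be closed with $\dim_{\Ha}\Sing\leq n-\alpha$. Let $g$ be a measurable metric on $\R^n$, smooth with $R(g)\geq0$ off $\Sing$, such that
\[
\|g-\delta\|_{L^\infty(\R^n)}\leq c(n)(\alpha-2).
\]
Then there is a smooth Ricci-DeTurck flow $(g_t)_{t>0}$ with background $\delta$ such that $R(g_t)\geq0$ for all $t>0$ and $g_t\to g$ in $C^\infty_\loc(\R^n\setminus\Sing)$ as $t\searrow0$.
\end{theorem}

Neither the exponent $2/3$ nor the linear dependence on $\alpha-2$ can be improved:

\begin{theorem}\label{thm:sharp}
Let $n\geq3$ and $2<\alpha<3-2/n$. There are a Cantor set $\Sing\subset\R^n$ of zero $(n-\alpha)$-dimensional Minkowski content and a metric $g$, uniformly bilipschitz to $\delta$ and smooth with $R(g)=0$ off $\Sing$, such that no sequence of smooth metrics on $\R^n$ with nonnegative scalar curvature converges to $g$ in $C^2_\loc(\R^n\setminus\Sing)$. If $\alpha-2$ is sufficiently small depending on $n$, one can also arrange that
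\[
\|g-\delta\|_{L^\infty(\R^n)}\leq C(n)(\alpha-2).
\]
\end{theorem}

These sets have zero $(n-2)$-dimensional Minkowski content, so both parts of \cite[Question 1]{BG} have a positive answer. The obstruction in Theorem \ref{thm:sharp} is negative mass.

\begin{remark}
The family in Theorem \ref{thm:main} is not obtained from a flow, and we do not claim a bilipschitz bound near $\Sing$ that is uniform in $t$.
\end{remark}

One borderline case is not decided by our results:

\begin{question}
Does Theorem \ref{thm:main} hold when $\dim_{\Ha}\Sing=2/3$ and $\Ha^{2/3}(\Sing)>0$?
\end{question}

The outline of the proof of Theorem \ref{thm:local} is that of Li -- Mantoulidis \cite{LM}: enlarge the metric conformally near $\Sing$, cut along minimal spheres, and fill these in using the collars of Mantoulidis -- Schoen \cite{MS}. The difficulty for a general $\Sing$ is to find the minimal spheres. We cover $\Sing$ by small balls, distribute a small total charge among them, and minimize area among enclosures of the balls in the resulting conformal metric. For every distribution of the charge, the minimizer stays away from \emph{some} charged ball. The Knaster -- Kuratowski -- Mazurkiewicz lemma then gives one distribution for which a minimizer stays away from \emph{all} the balls. The problem of choosing a conformal factor so that a least area enclosure is a minimal surface also appears in the conformal conjecture of Bray -- Jauregui \cite{BJ}; see also \cite{Ja}.

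The paper is arranged as follows. Section \ref{sec:prelim} collects the results that we quote. In Section \ref{sec:step1} we enclose $\Sing$ by a stable minimal surface. In Section \ref{sec:step2} we fill it in and prove Theorems \ref{thm:local} and \ref{thm:main}. Sections \ref{sec:flow} and \ref{sec:examples} are independent of these two steps and contain the proofs of Theorems \ref{thm:flow} and \ref{thm:sharp}.

\section{Preliminaries}\label{sec:prelim}

Balls, distances and the volume $|\cdot|$ are Euclidean, and $\T(\Sing,r)=\{x:\dist(x,\Sing)<r\}$. For a ball $B$, we write $kB$ for the concentric ball with $k$ times the radius. We call $g$ \emph{$\Lambda$-bilipschitz} if $\Lambda^{-1}\delta\leq g\leq\Lambda\delta$, and we measure $g-\delta$ in the operator norm. Positive constants $c,C$ may change from line to line. We often use the formula
\begin{equation}\label{eq:conformal}
R\big(u^{\frac4{n-2}}g\big)=u^{-\frac{n+2}{n-2}}\Big(R(g)u-\tfrac{4(n-1)}{n-2}\Delta_gu\Big).
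\end{equation}

\subsection{Green's functions}
Let $g$ be a measurable $\Lambda$-bilipschitz metric on $\R^3$. By \cite[Section 7]{LSW}, $-\Delta_g$ has a Green's function $G$ with
\begin{equation}\label{eq:green}
c(\Lambda)|x-y|^{-1}\leq G(x,y)\leq C(\Lambda)|x-y|^{-1}.
\end{equation}
Nonnegative $g$-harmonic functions on $\R^3$ are constant, by Moser's Harnack inequality. So if $g$ is smooth, the Riesz decomposition of a smooth positive superharmonic function reads
\begin{equation}\label{eq:riesz}
u=c_0+\int G(\cdot,y)\,d\mu(y),\qquad c_0\geq0,\quad\mu\geq0.
\end{equation}
We need a version of the classical Evans potential.

\begin{lemma}\label{lem:evans}
Suppose that $g$ is smooth off a closed set $\Sing$ with $\Ha^1(\Sing)=0$. There is a continuous $\Psi:\R^3\to[0,\infty]$ which is infinite on $\Sing$, is smooth and $g$-harmonic off $\Sing$, and satisfies $\Psi\leq C(\Lambda)/\dist(\cdot,\Sing)$.
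\end{lemma}
\begin{proof}
Choose open balls $B(y_k,\rho_k)$, with $y_k\in\Sing$ and $\sum\rho_k\leq1$, that cover each point of $\Sing$ infinitely often. Set $\Psi=\sum\rho_kG(\cdot,y_k)$. By \eqref{eq:green} the series converges locally uniformly off $\Sing$ and obeys the stated bound. Its $k$th term is at least $c(\Lambda)$ on the $k$th ball, so $\Psi\to\infty$ at each point of $\Sing$.
\end{proof}

\subsection{Perimeter and the KKM lemma}
We write $P(E;A)$ for the Euclidean perimeter of $E$ in $A$, and $P(E)=P(E;\R^3)$. Inclusions between sets of finite perimeter are understood up to null sets. If $g$ is smooth and $\Lambda$-bilipschitz, the perimeter with respect to $u^4g$ lies within a factor $\Lambda$ of $\int_{\partial^*E}u^4\,d\Ha^2$. We use the standard compactness and semicontinuity theorems, the isoperimetric inequalities, and submodularity:
\begin{equation}\label{eq:submod}
P(E\cup F)+P(E\cap F)\leq P(E)+P(F).
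\end{equation}
The last inequality holds for every smooth metric. In a smooth Riemannian three-manifold, a local minimizer of perimeter is represented by an open set with smooth boundary. See \cite{Mag,Si}.

\begin{lemma}[\cite{KKM}]\label{lem:kkm}
Let $\varepsilon>0$ and $\Pi=\{m\in[0,\infty)^\ell:\sum m_i=\varepsilon\}$. Let $K_1,\dots,K_\ell\subset\Pi$ be closed. If every $m\in\Pi$ lies in $K_i$ for some $i$ with $m_i>0$, then $\bigcap_iK_i\neq\emptyset$.
\end{lemma}

\subsection{Metrics on the three-ball}
By Alexander's theorem, a smoothly embedded sphere in $\R^3$ bounds a smooth ball. A \emph{round cylinder} is the product of a round two-sphere and an interval.

\begin{theorem}\label{thm:caps}
Let $D$ be a closed three-ball. Near $\partial D$, fix a metric that is a round cylinder with $\partial D$ as a cross section. Then $D$ has a metric with $R>0$ that agrees with the given one near $\partial D$. Any two such metrics are joined by a smooth path of metrics with $R>0$ that is constant near $\partial D$.
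\end{theorem}
\begin{proof}
For existence, use a rotationally symmetric cap (a torpedo metric), the uniqueness of collars, and the fact that diffeomorphisms of $S^2$ extend over the ball \cite{Sm}. Given two such metrics, attach a torpedo to the outside of $D$. We obtain two metrics on $S^3$ that equal the same torpedo on a disc containing $\partial D$ in its interior. The space of metrics with $R>0$ on $S^3$ is path connected by Marques \cite{Mar}. The inclusion of the subspace of metrics that equal a fixed torpedo on a disc is a weak homotopy equivalence, by the Gromov -- Lawson -- Chernysh theorem \cite{EF}. This gives a continuous path, which can be made smooth since $R>0$ is an open condition.
\end{proof}

\subsection{Ricci-DeTurck flow}
The Ricci-DeTurck flow with background $\delta$ is $\partial_tg=-2\Ric(g)+\mathcal L_Wg$, where $W^k=g^{ij}\Gamma^k_{ij}$ in Euclidean coordinates. Since $\Delta_g+W^k\partial_k=g^{ij}\partial_i\partial_j$, its scalar curvature satisfies
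\begin{equation}\label{eq:Rev}
\partial_tR=g^{ij}\partial_i\partial_jR+2|\Ric|^2\geq g^{ij}\partial_i\partial_jR+\tfrac2nR^2.
\end{equation}

\begin{theorem}[{\cite[Theorem 4.3]{KL}, \cite[Theorem 2.4]{BG}}]\label{thm:KL}
There are $\varepsilon_1(n),C_1(n)>0$ with the following property. If $g$ is measurable, smooth off a closed set $\Sing$, and $\|g-\delta\|_{L^\infty}<\varepsilon_1$, then there is a smooth Ricci-DeTurck flow $(g_t)_{t>0}$ with $\|g_t-\delta\|_{L^\infty}\leq C_1\|g-\delta\|_{L^\infty}$ that converges to $g$ in $C^\infty_\loc(\R^n\setminus\Sing)$ as $t\searrow0$.
\end{theorem}

\section{Step 1: enclosing the singular set by a minimal surface}\label{sec:step1}

In this section $c$ and $C$ depend only on $\Lambda$. No curvature assumption is needed for the following result.

\begin{theorem}\label{thm:enclose}
Let $g$ be a measurable $\Lambda$-bilipschitz metric on $\R^3$, smooth off a nonempty compact set $\Sing$ with $\Ha^{2/3}(\Sing)=0$. Let $d>0$. For all sufficiently small $\varepsilon>0$ there are a smooth function $u\geq1$ on $\R^3$ and bounded open sets $V,\Omega$ with $\Sing\subset V\subset\overline V\subset\Omega$ such that:
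\begin{enumerate}
\item $u$ is constant on $V$, and $\Delta_gu\leq0$ off $\Sing$;
\item outside $\overline{\T(\Sing,d)}$ we have $\Delta_gu=0$ and $u\leq1+C\varepsilon/d$;
\item $\partial\Omega$ is a smooth embedded stable minimal surface for $u^4g$;
\item the compact region bounded by any component of $\partial\Omega$ lies in $\T(\Sing,3d)$.
\end{enumerate}
\end{theorem}

We first prove a density estimate that is uniform over all superharmonic conformal factors. It is De Giorgi's argument, carried out on spheres chosen as in Cartan's lemma.

\begin{lemma}\label{lem:density}
Let $\hat g$ be a smooth $\Lambda$-bilipschitz metric on $\R^3$, and let $u>0$ be smooth with $\Delta_{\hat g}u\leq0$. Suppose that the $u^4\hat g$-perimeter of $E$ is finite and is at most that of $E\cup B'$ for every ball $B'$. If $B$ is a ball of radius $r$ with $B\subset E$ and $|2B\setminus E|>0$, then $P(E;4B)\geq cr^2$.
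\end{lemma}
\begin{proof}
After translating, dilating and multiplying $u$ by a constant, we may assume $B=B(0,1)$ and $\inf_{4B}u=1$. Write $u$ as in \eqref{eq:riesz} and let $\mu'=\mu|_{8B}$. By \eqref{eq:green}, $\mu'$ has mass at most $C$, and the values of the potential of $\mu-\mu'$ at any two points of $4B$ are comparable. Hence, for $x\in4B$,
\begin{equation}\label{eq:ubound}
u(x)\leq C+C\int\frac{d\mu'(y)}{|x-y|}\leq C+C\int_0^1\mu'(B(x,t))\,\frac{dt}{t^2}.
\end{equation}

Apply the weak type $(1,1)$ maximal inequality on $\R$ to the image of $\mu'$ under $y\mapsto|y|$. It gives a set $J_0\subset(2,4)$ of measure at least $3/2$ such that $\mu'(B(x,t))\leq Ct$ whenever $|x|\in J_0$ and $t>0$. We also have $\mu'(B(x,t))\leq Ct^3\mathsf M(x)$, where $\mathsf M$ is the Hardy--Littlewood maximal function of $\mu'$ on $\R^3$. A weighted geometric mean of these bounds is
\[
\mu'(B(x,t))\leq Ct^{17/16}\mathsf M(x)^{1/32}.
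\]
So \eqref{eq:ubound} gives $u(x)^{16}\leq C+C\mathsf M(x)^{1/2}$ when $|x|\in J_0$. The weak type inequality on $\R^3$ shows that $\int_{4B}\mathsf M^{1/2}\leq C$. By Chebyshev's inequality there is $J\subset J_0$ of measure at least $1$ with
\[
\int_{\partial(sB)}u^{16}\,d\Ha^2\leq C\qquad\text{for }s\in J.
\]

Let $z(s)=|sB\setminus E|$, so that $z'(s)=\Ha^2(\partial(sB)\setminus E)\leq C$ for almost every $s<4$. For almost every $s\in J$, comparison with $E\cup sB$ and H\"older's inequality give
\[
P(E;sB)\leq\int_{\partial^*E\cap sB}u^4\,d\Ha^2\leq C\int_{\partial(sB)\setminus E}u^4\,d\Ha^2\leq Cz'(s)^{3/4}.
\]
The isoperimetric inequality now yields $z^{2/3}\leq C(P(E;sB)+z')\leq C(z')^{3/4}$. Since $z>0$ on $[2,4]$, this says that $(z^{1/9})'\geq c$ almost everywhere on $J$. As $z$ is nondecreasing, $|4B\setminus E|=z(4)\geq c$. Also $|4B\cap E|\geq|B|$, and the relative isoperimetric inequality in $4B$ finishes the proof.
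\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:enclose}]
Let $a=c_1d^2$, where the small constant $c_1(\Lambda)$ is fixed in the last paragraph. Since $\Ha^2(\Sing)=0$, there is a finite union of open balls $W\supset\Sing$ with $P(W)\leq a$. Choose $d_1\in(0,d)$ with $\T(\Sing,d_1)\subset W$, and let $0<\varepsilon\leq d_1$. Given $\eta>0$, to be chosen in Claim \ref{cl:cover}, cover $\Sing$ by open balls
\[
B_i=B(x_i,r_i),\quad i=1,\dots,\ell,\qquad x_i\in\Sing,\quad r_i<d_1,\quad\sum_ir_i^{2/3}\leq\eta.
\]
Put $O=\bigcup_iB_i$.

Let $G$ be the Green's function of $g$, and let $\Psi$ be as in Lemma \ref{lem:evans}. Choose $L\geq\max_ir_i^{-1}$ so large that $G(\cdot,x_i)+\Psi\leq L$ outside $\T(\Sing,d_1)$ for all $i$. Let $f$ be smooth, concave and nondecreasing, with $f(s)=s$ for $s\leq L$ and $f$ constant for $s\geq2L$. Set
\[
v_i=f\big(G(\cdot,x_i)+\Psi\big),\qquad V=O\cap\{\Psi>2L\}.
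\]
Each $v_i$ is bounded and smooth on $\R^3$, constant on $V$, $g$-superharmonic off $\Sing$, and $g$-harmonic outside $\overline{\T(\Sing,d_1)}$. By \eqref{eq:green},
\begin{equation}\label{eq:vi}
v_i\geq c/r_i\ \text{ on }4B_i,\qquad 0<v_i\leq C/\dist(\cdot,\Sing).
\end{equation}
By interpolating between $g$ and $\delta$, choose a smooth $\Lambda$-bilipschitz metric $\hat g$ that equals $g$ outside a compact subset of $V$. Then $\Delta_{\hat g}v_i\leq0$ on all of $\R^3$.

For $m$ in the simplex $\Pi$ of Lemma \ref{lem:kkm}, let
\[
u_m=1+\sum_im_iv_i.
\]
Every $u_m$ satisfies (1) and (2), and $1\leq u_m\leq C$ outside $\T(\Sing,d_1)$. Let $P_m$ be the perimeter with respect to $u_m^4\hat g$. An \emph{$m$-minimizer} is a set that minimizes $P_m$ among sets of finite volume containing $O$. The set $W$ is a competitor with $P_m(W)\leq Ca$, and $P\leq CP_m$. So a minimizing sequence has bounded perimeter and, by the isoperimetric inequality, bounded volume. A subsequence converges in $L^1_\loc$ to an $m$-minimizer. Every $m$-minimizer $E$ satisfies
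\begin{equation}\label{eq:small}
P(E)\leq CP_m(E)\leq Ca,\qquad|E|\leq Ca^{3/2}.
\end{equation}
Define
\[
K_i=\{m\in\Pi:\text{some $m$-minimizer contains }2B_i\}.
\]

\begin{claim}
Each $K_i$ is closed.
\end{claim}
\begin{proof}[Proof of Claim]
Let $m^k\to m$, and let $E_k\supset2B_i$ be $m^k$-minimizers. Since $u_{m^k}/u_m\to1$ uniformly, $(E_k)$ is a minimizing sequence for $P_m$. A subsequential limit is an $m$-minimizer containing $2B_i$.
\end{proof}

\begin{claim}\label{cl:cover}
If $\eta$ is small depending on $\varepsilon$, $a$ and $\Lambda$, then every $m\in\Pi$ lies in $K_i$ for some $i$ with $m_i>0$.
\end{claim}
\begin{proof}[Proof of Claim]
Suppose this fails for $m$, and let $E$ be an $m$-minimizer. Lemma \ref{lem:density} gives $P(E;4B_i)\geq cr_i^2$ whenever $m_i>0$. Since $u_m^4\geq\sum_im_i^4v_i^4$ pointwise, \eqref{eq:vi} and \eqref{eq:small} imply
\[
Ca\geq\sum_im_i^4\int_{\partial^*E\cap4B_i}v_i^4\,d\Ha^2\geq c\sum_im_i^4r_i^{-2}.
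\]
No bound on the overlap of the balls is needed here. By H\"older's inequality,
\[
\varepsilon=\sum_im_i\leq\Big(\sum_im_i^4r_i^{-2}\Big)^{1/4}\Big(\sum_ir_i^{2/3}\Big)^{3/4}\leq Ca^{1/4}\eta^{3/4},
\]
which is false for small $\eta$.
\end{proof}

By Lemma \ref{lem:kkm} there is $m\in\bigcap_iK_i$. Set $u=u_m$. By \eqref{eq:submod}, a finite union of $m$-minimizers is an $m$-minimizer, so a single $m$-minimizer $\Omega$ contains all the balls $2B_i$. Thus $\Omega$ contains a neighborhood of $\overline O$, and it minimizes $P_m$ locally outside $\overline O$. We may therefore take $\Omega$ open, with smooth boundary disjoint from $\overline O$. Near this boundary $\hat g=g$ and all small variations are admissible, so it is minimal and stable for $u^4g$.

It remains to locate $\Omega$. Suppose that $x\in\overline\Omega$ and $\dist(x,\Sing)\geq2d$. The ball $B(x,d)$ misses $O$, and $1\leq u\leq C$ on it. For $0<s<d$ let $z(s)=|\Omega\cap B(x,s)|>0$. Comparison with $\Omega\setminus B(x,s)$ and the isoperimetric inequality give $z^{2/3}\leq Cz'$ almost everywhere, so $|\Omega|\geq cd^3$. This contradicts \eqref{eq:small} if $c_1$ is small. Hence $\overline\Omega\subset\T(\Sing,2d)$. Finally, a compact region $D$ bounded by a component of $\partial\Omega$ has $|D|\leq Ca^{3/2}$. If $D$ contained a point outside $\T(\Sing,3d)$, it would contain the ball of radius $d$ about that point. This is also impossible for small $c_1$, which proves (4).
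\end{proof}

\section{Step 2: necks and caps}\label{sec:step2}

We now turn a stable minimal sphere into a round neck, through metrics of positive scalar curvature. The last of the three deformations below uses the collar of \cite{MS}. The first uses a logarithmic cutoff, as is customary in gluing arguments (cf.\ \cite{BH}).

\begin{lemma}\label{lem:neck}
Let $\Sigma$ be a closed, connected, embedded, two-sided stable minimal surface in an oriented three-manifold with a metric $h$ such that $R(h)>0$. Then $\Sigma$ is a sphere. Moreover, there is a smooth path of metrics with $R>0$, starting at $h$ and constant outside any prescribed neighborhood of $\Sigma$, whose final metric is, near $\Sigma$, a round cylinder with $\Sigma$ as a cross section.
\end{lemma}
\begin{proof}
Consider a metric $N_s^2\,ds^2+\gamma_s$ on the product of $\Sigma$ with an interval. Let $K$, $A=\partial_s\gamma/(2N)$ and $H=\tr A$ be the Gauss curvature, second fundamental form and mean curvature of the slices. The scalar curvature is
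\[
R=Q-2N^{-1}\partial_sH-H^2-|A|^2,\qquad Q:=2K-2N^{-1}\Delta_\gamma N.
\]
Hence, for any smooth function $\sigma(s)$ with values in the interval,
\begin{equation}\label{eq:reparam}
R\big(N_{\sigma(s)}^2\,ds^2+\gamma_{\sigma(s)}\big)=(1-\sigma'^2)\,Q+\sigma'^2R-2\sigma''H/N,
\end{equation}
where $Q,R,H,N$ belong to the original metric and are evaluated at $\sigma(s)$.

Stability and the Gauss equation give
\[
\int_\Sigma|\nabla\varphi|^2+K\varphi^2\geq\frac12\int_\Sigma\big(R(h)+|A|^2\big)\varphi^2.
\]
So the first eigenvalue $\lambda_1$ of $-\Delta+K$ is positive, and $\varphi=1$ shows that $\Sigma$ is a sphere. Let $\phi>0$ be the first eigenfunction with unit $L^2$ norm. Choose a defining function $s$ for $\Sigma$ with $|\nabla s|=1/\phi$ on $\Sigma$. The flow of $\nabla s/|\nabla s|^2$ puts $h$ in the above form on $\Sigma\times[-s_0,s_0]$, with $N_0=\phi$. At $s=0$ we have $Q=2\lambda_1$ and $H=0$. For small $s_0$, this collar lies in the prescribed neighborhood, and on it $Q,R\geq c_0>0$ and $|H/N|\leq C_0|s|$.

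Given $\eta\in(0,1)$, take a smooth $\chi:\R\to[0,1]$ with $\chi=0$ near $0$, $\chi=1$ for $|s|\geq s_0/2$, and $|s\chi'|+|s^2\chi''|\leq\eta$. A slowly varying function of $\log|s|$ will do. For $\tau\in[0,1]$ set $\sigma(s)=s(1-\tau+\tau\chi(s))$. Then
\[
|\sigma|\leq|s|,\qquad|\sigma'|\leq1+\eta,\qquad|s\sigma''|\leq2\eta.
\]
So \eqref{eq:reparam} is at least $c_0-O(\eta)$, which is positive for small $\eta$. This first path ends at a metric that equals $\phi^2ds^2+\gamma_0$ near $\Sigma$.

In that region, multiplying $ds^2$ by a positive function of $s$ leaves the scalar curvature unchanged. A second path therefore stretches the region to $(\Sigma\times[-L,L],\phi^2ds^2+\gamma_0)$, with $\Sigma=\{s=0\}$ and $L$ as large as we wish.

Write $\gamma_0=e^{2w}\gamma_*$ with $\gamma_*$ round. For the metrics $e^{2(1-\rho)w}\gamma_*$, $\rho\in[0,1]$, the form $\int|\nabla\varphi|^2+K\varphi^2$ is affine in $\rho$. It is positive definite at both ends, hence throughout. Rescale these metrics to have equal areas and apply Moser's trick. We obtain a smooth path $\bar\gamma_\rho$ from $\gamma_0$ to a round metric, with constant area form and $\lambda_1>0$. Let $\phi_\rho$ be the positive normalized first eigenfunctions, which depend smoothly on $\rho$. The metric $\phi_\rho^2\,d\rho^2+\bar\gamma_\rho$ has $H=0$ and $Q=2\lambda_1(\bar\gamma_\rho)>0$. Apply \eqref{eq:reparam} to it with $\sigma(s)=\tau\beta(s/L)$, where $\tau\in[0,1]$ and $\beta\in C^\infty_c((-1,1);[0,1])$ equals $1$ near $0$. The scalar curvature is $Q+O(L^{-2})$, which is positive for large $L$. This third path starts at $\phi^2ds^2+\gamma_0$. Since $\phi_1$ is constant, its final metric is a round cylinder near $s=0$.
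\end{proof}

Let $g$ and $\Sing$ be as in Theorem \ref{thm:enclose}, and let $U\supset\Sing$ be open with $R(g)>0$ on $U\setminus\Sing$. Denote by $\M(U)$ the set of smooth metrics on $\R^3$ that have $R>0$ on $U$ and equal $g$ outside a compact subset of $U$. For a path in $\M(U)$ we require one compact subset for the whole path.

\begin{lemma}\label{lem:fill}
The set $\M(U)$ is nonempty. There is an open set $V$ with $\Sing\subset V\subset U$ such that any two elements of $\M(V)$ are joined by a smooth path in $\M(U)$.
\end{lemma}
\begin{proof}
Choose $d$ with $\overline{\T(\Sing,5d)}\subset U$, and $\zeta\in C_c^\infty(\T(\Sing,5d);[0,1])$ equal to $1$ on $\T(\Sing,4d)$. Take $u,V,\Omega$ from Theorem \ref{thm:enclose}, and put $u_\tau=1+\tau\zeta(u-1)$ for $\tau\in[0,1]$. By \eqref{eq:conformal}, $R(u_\tau^4g)>0$ on $\T(\Sing,4d)\setminus\Sing$. On the compact set $\overline{\T(\Sing,5d)}\setminus\T(\Sing,4d)$, the function $R(g)$ has a positive minimum. On the same set, item (2) and interior elliptic estimates give $\|u-1\|_{C^2}\leq C(g,\Sing,d)\varepsilon$. So for small $\varepsilon$,
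\begin{equation}\label{eq:positive}
R(u_\tau^4g)>0\quad\text{on }U\setminus\Sing\text{ for all }\tau\in[0,1].
\end{equation}

The components of $\partial\Omega$ are stable minimal surfaces for $u_1^4g$. By Lemma \ref{lem:neck} they are spheres, so they bound closed balls, which lie in $\T(\Sing,3d)$. Any two of these balls are nested or disjoint. Let $D_1,\dots,D_k$ be the maximal ones. The complement of $\bigcup D_j$ is connected, unbounded and disjoint from $\partial\Omega$, so $\Omega\subset\bigcup D_j$. Apply Lemma \ref{lem:neck} to the spheres $\partial D_j$, in disjoint neighborhoods contained in $\T(\Sing,4d)\setminus\overline V$. Then replace the metric on each $D_j$ by one from Theorem \ref{thm:caps}. The result belongs to $\M(U)$.

Now let $h,h'\in\M(V)$. Since $u_\tau$ is constant on $V$, \eqref{eq:positive} shows that $u_\tau^4h$ and $u_\tau^4h'$ are paths in $\M(U)$. Both end at metrics equal to $u_1^4g$ outside $V$. Apply the neck deformation of the previous paragraph to both. The resulting metrics agree outside $\bigcup D_j$ and equal the same round cylinder near each $\partial D_j$. Theorem \ref{thm:caps} joins them by a path supported in $\bigcup D_j$. We concatenate these paths after making them stationary near their endpoints.
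\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Since $\Ha^1(\Sing)=0$, the locally compact set $\Sing$ is totally disconnected. It is therefore a countable disjoint union of compact, relatively open subsets, each contained in a chart. As $\Sing$ is closed, these pieces form a locally finite family, and they have a locally finite family of disjoint open neighborhoods. It suffices to treat one piece, changing the metric only in a compact subset of its neighborhood. After passing to the chart and interpolating with $\delta$ away from the piece, we are in the setting of Lemma \ref{lem:fill}.

By that lemma we can choose neighborhoods $W_1\supset W_2\supset\cdots$ of the piece, with $W_1$ as small as we like, such that $W_j\subset U_{1/(j+1)}$ and any two elements of $\M(W_{j+1})$ are joined in $\M(W_j)$. Pick $h_j\in\M(W_{j+1})$. For $t\in[\frac1{j+1},\frac1j]$, let $g_t$ be a smooth path in $\M(W_j)$ from $h_{j+1}$ to $h_j$, stationary near its endpoints. For $t\geq1$, let $g_t=h_1$. This family has the required properties.
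\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Psi$ be as in Lemma \ref{lem:evans}. Let $\psi$ be a constant multiple of $\int G(\cdot,y)e^{-|y|^2}d\mathrm{vol}_g(y)$ with $0<\psi\leq1$. Off $\Sing$, the function $\psi$ is smooth and $\Delta_g\psi<0$. Choose a smooth concave $\theta:\R\to\R$ with $\theta(s)=s$ for $s\leq-\frac12$ and $\theta(s)=0$ for $s\geq\frac12$. Off $\Sing$, define
\[
a_t=1+t(\psi+\Psi),\qquad b=2+\psi,\qquad w_t=b+\theta(a_t-b).
\]
Since $0\leq\theta'\leq1$, the expression for $w_t$ is nondecreasing in $a_t$ and in $b$, so $w_t\geq1$. Also
\[
\Delta_gw_t=\theta'\Delta_ga_t+(1-\theta')\Delta_gb+\theta''|\nabla(a_t-b)|^2<0.
\]
Thus $w_t^4g$ and $b^4g$ have positive scalar curvature off $\Sing$. Where $t\Psi>3$ we have $w_t=b$. On any compact subset of $\R^3\setminus\Sing$ we have $w_t=a_t$ for small $t$.

Let $Y\supset\Sing$ be a union of open balls whose radii sum to at most $1$. Apply Theorem \ref{thm:local} to $b^4g$ with $U_t=Y\cap\{t\Psi>4\}$, and call the resulting family $\tilde g_t$. Set
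\[
g_t=\tilde g_t\ \text{ on }\{t\Psi>3\},\qquad g_t=w_t^4g\ \text{ on }\{t\Psi<4\}.
\]
These two sets are open in space-time and the definitions agree on their overlap. So $(g_t)$ is a smooth family with $R(g_t)>0$. On a compact subset of $\R^3\setminus\Sing$ it equals $a_t^4g$ for small $t$, which gives the convergence. Finally, $g_t\geq\Lambda^{-1}\delta$ outside $Y$, and $\{|x|:x\in Y\}$ has measure at most $2$. Hence divergent curves have infinite length, and $g_t$ is complete.
\end{proof}

\section{Ricci-DeTurck flow and Hausdorff dimension}\label{sec:flow}

We derive Theorem \ref{thm:flow} from the following statement, which requires no derivative bounds on the flow.

\begin{theorem}\label{thm:removable}
Let $(g_t)_{t\in(0,T)}$ be a smooth Ricci-DeTurck flow on $\R^n$ with $\lambda\delta\leq g_t\leq\Lambda\delta$, where $\vartheta:=\lambda/\Lambda>2/n$. Let $\Sing$ be closed with $\Ha^{n\vartheta-2}(\Sing)=0$. If $\liminf_{t\searrow0}\inf_KR(g_t)\geq0$ for every compact $K\subset\R^n\setminus\Sing$, then $R(g_t)\geq0$ for all $t\in(0,T)$.
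\end{theorem}

The proof treats the quadratic term in \eqref{eq:Rev} as an absorption term, as in the theory of removable initial singularities for semilinear heat equations \cite{BF,BP}. Consider operators $\Lo=\partial_t-a^{ij}(x,t)\partial_i\partial_j$ with $\vartheta I\leq(a^{ij})\leq I$. Call a smooth function $Y>0$ a \emph{supersolution} if $\Lo Y+Y^2\geq0$ for all such operators. This property is preserved by translations and by the scaling $Y\mapsto r^{-2}Y(x/r,t/r^2)$. A sum of two or more supersolutions satisfies the strict inequality.

\begin{lemma}\label{lem:barrier}
There is a supersolution $Y$ on $\R^n\times(0,\infty)$ with $Y\geq1/t$ on $B(0,1)\times(0,1)$ and $Y\leq C(n)t^{-n\vartheta/2}$ for $t\geq1$.
\end{lemma}
\begin{proof}
All constants here depend only on $n$. The function $\Gamma=(1+t)^{-n\vartheta/2}\exp\big(-\frac{|x|^2}{4(1+t)}\big)$ satisfies
\[
\frac{\Lo\Gamma}\Gamma=\frac{\tr a-n\vartheta}{2(1+t)}+\frac{|x|^2-a^{ij}x_ix_j}{4(1+t)^2}\geq0.
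\]
Fix a smooth $q\geq0$ with $q=0$ for $|x|\leq1$ and $q=|x|^2$ for $|x|\geq2$. Its Hessian is bounded, so $|\nabla q|^2\leq Cq$. Put $\sigma=t+q(x)$ and $\Phi=1+1/\sigma$. Then $|\Lo\Phi|\leq C\sigma^{-2}$ and $|\nabla\Phi|\leq C\sigma^{-3/2}$, whence
\[
\Lo(\Gamma\Phi)\geq-C\Gamma\Big(\sigma^{-2}+\frac{|x|}{1+t}\,\sigma^{-3/2}\Big).
\]
Where $\sigma\geq1$ we have $|x|\leq2\sigma^{1/2}$ and $1+t\leq2\sigma$, so the right side is at least $-C_2\Gamma(1+t)^{-2}$ for some $C_2(n)$. Set
\[
Y=Ae^{-C_2/(1+t)}\,\Gamma\Phi.
\]
Then $\Lo Y\geq0$ where $\sigma\geq1$. Where $\sigma<1$ we have $t<1$ and $|x|<2$, so $\Lo Y\geq-CA\sigma^{-2}$ and $Y\geq cA/\sigma$. For large $A(n)$, therefore, $Y$ is a supersolution and $Y\geq1/t$ on $B(0,1)\times(0,1)$. For $t\geq1$ we have $\Phi\leq2$, which gives the upper bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:removable}]
Let $w(x,t)=-\frac{2\lambda}nR(g_{\lambda t})(x)$ and $a^{ij}=\lambda g_{\lambda t}^{ij}$. By \eqref{eq:Rev}, $\Lo w+w^2\leq0$. Direct differentiation shows that the Keller--Osserman function
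\[
Z_L(x)=(4n+24)L^2(L^2-|x|^2)^{-2}
\]
is a supersolution on $B(0,L)$. It is at least $L^{-2}$, and it tends to infinity at $\partial B(0,L)$. If $Y'$ is a supersolution and $w<Y'+Z_L$ on $B(0,L)$ at some positive time, then this inequality persists. Indeed, at a first point of contact we would have $\Lo(Y'+Z_L)\leq\Lo w\leq-w^2=-(Y'+Z_L)^2$, contrary to the strict inequality for sums.

Take first $Y'=1/(t-s)$ for $t>s>0$. Letting $s\to0$ and $L\to\infty$ gives $w\leq1/t$.

Now fix $(x_0,t_0)$, $L>|x_0|$ and $\eta>0$. Cover $\Sing\cap\overline{B(0,L)}$ by a finite nonempty family of open balls $B(x_i,r_i)$ with $r_i^2<t_0$ and $\sum r_i^{n\vartheta-2}<\eta$. With $Y$ from Lemma \ref{lem:barrier}, take
\[
Y'(x,t)=\sum_ir_i^{-2}\,Y\Big(\frac{x-x_i}{r_i},\frac t{r_i^2}\Big).
\]
For small $t$ we have $w\leq1/t\leq Y'$ on the balls. The rest of $\overline{B(0,L)}$ is a compact subset of $\R^n\setminus\Sing$, on which $w<L^{-2}$ for small $t$. Hence $w<Y'+Z_L$ for all small $t$, and so for all $t$. In particular,
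\[
w(x_0,t_0)\leq C\eta\,t_0^{-n\vartheta/2}+Z_L(x_0).
\]
Letting $\eta\to0$ and then $L\to\infty$ gives $w\leq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flow}]
With the constants of Theorem \ref{thm:KL}, choose $c(n)$ so that $(n-2)c(n)<\varepsilon_1$ and $2nC_1c(n)<1$. Put $\varepsilon=C_1c(n)(\alpha-2)$. The flow given by that theorem satisfies $(1-\varepsilon)\delta\leq g_t\leq(1+\varepsilon)\delta$. With $\vartheta=(1-\varepsilon)/(1+\varepsilon)$ we have
\[
n\vartheta-2\geq n-2-2n\varepsilon>n-\alpha\geq0.
\]
So $\Ha^{n\vartheta-2}(\Sing)=0$, and Theorem \ref{thm:removable} applies.
\end{proof}

\section{Sharpness of the thresholds}\label{sec:examples}

We prove Theorem \ref{thm:sharp}. We start with a conformally flat metric of negative mass that degenerates on a Cantor set $E$. We then change coordinates so that the metric becomes bilipschitz and $E$ becomes a smaller Cantor set. The coordinate change is a map of the type used by Gehring -- V\"ais\"al\"a \cite{GV}. In this section $c$ and $C$ depend only on $n$. We write $\U\mu(x)=\int|x-y|^{2-n}d\mu(y)$, and refer to \cite{La} for classical potential theory.

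\subsection{The construction}
Let $B=B(0,1)$. By Harnack's inequality and the gradient estimate, there is $C_H(n)$ such that every positive harmonic function $h$ on $2B$ satisfies
\begin{equation}\label{eq:harnack}
\sup_Bh\leq C_H\inf_Bh,\qquad\osc_{B(a,\rho)}\log h\leq C_H\,\rho\,\osc_B\log h\quad\text{if }B(a,\rho)\subset\tfrac12B.
\end{equation}
Fix $r_0=r_0(n)\leq1/4$ with $C_Hr_0\leq\frac12$ and $C_H(2r_0)^{n-2}\leq\frac12$.

A \emph{configuration} consists of disjoint closed balls $\overline{B(a_i,2\rho)}\subset r_0B$, $i=1,\dots,N$, with $N\rho^{n-2}>1$. Set
\[
\gamma=1-(N\rho^{n-2})^{-1},\qquad I=\max_i\frac1N\sum_{j\neq i}|a_i-a_j|^{2-n}.
\]
Let $f_i(x)=a_i+\rho x$, and let $E=\bigcup_if_i(E)$ be the associated Cantor set. For a word $w=i_1\cdots i_k$ of length $|w|=k\geq0$, put
\[
f_w=f_{i_1}\circ\dots\circ f_{i_k},\quad B_w=f_w(B),\quad E_w=f_w(E),\quad A_w=\overline{B_w}\setminus\textstyle\bigcup_iB_{wi}.
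\]
Note that $E\cap2B_w=E_w\subset r_0B_w$.

Let $\nu$ be the probability measure on $E$ with $\nu(E_w)=N^{-|w|}$. For $x\in E_{wi}$, the contribution of $E_w\setminus E_{wi}$ to $\U\nu(x)$ lies between $c(1-\gamma)^{|w|}$ and $CI(1-\gamma)^{|w|}$. Summing gives $c/\gamma\leq\U\nu\leq CI/\gamma$ on $E$. So $E$ has positive capacity, and by self-similarity and Wiener's criterion all its points are regular. Let $\mu$ be its equilibrium measure, so that $\U\mu$ is continuous and equals $1$ on $E$. Put $\kappa=\mu(E)$. Monotonicity of capacity and the identity $\int\U\nu\,d\mu=\int\U\mu\,d\nu=1$ give
\begin{equation}\label{eq:kappa}
\kappa\leq r_0^{n-2},\qquad c\gamma/I\leq\kappa\leq C\gamma.
\end{equation}

Define
\[
u=1-\U\mu,\qquad h_w=u+\U(\mu|_{E_w}),\qquad\tau_w=\sup_{B_w}h_w.
\]
The function $u$ is subharmonic on $\R^n$, vanishes on $E$, and is positive and harmonic off $E$. The function $h_w$ is positive and harmonic on $2B_w$. Also $u\leq h_{wi}\leq h_w$ and $h_\emptyset=1$. The equilibrium measure $\mu_w$ of $E_w$ has mass $\kappa\rho^{(n-2)|w|}$, and
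\[
\mu(E_w)=\int_{E_w}\U\mu_w\,d\mu=\int\U(\mu|_{E_w})\,d\mu_w=\int h_w\,d\mu_w.
\]
By \eqref{eq:harnack}, it follows that
\begin{equation}\label{eq:mass}
C_H^{-1}\kappa\tau_w\rho^{(n-2)|w|}\leq\mu(E_w)\leq\kappa\tau_w\rho^{(n-2)|w|}.
\end{equation}
On $\partial B_w$ this gives $h_w-u\leq2^{n-2}\kappa\tau_w\leq\tau_w/(2C_H)$, so
\begin{equation}\label{eq:boundary}
u\geq\tau_w/(2C_H)\quad\text{on }\partial B_w.
\end{equation}
Apply Harnack's inequality to $u\circ f_w$ on the compact connected subset $A_\emptyset$ of $2B\setminus E$, and use $\partial B_{wi}\subset A_w$. We find $c_*>0$, depending on the configuration but not on $w$, with
\begin{equation}\label{eq:ratios}
c_*\leq u/\tau_w\leq1\ \text{ on }A_w,\qquad c_*\leq\tau_{wi}/\tau_w\leq1.
\end{equation}

Put $\lambda_{wi}=(\tau_{wi}/\tau_w)^{2/(n-2)}$. Define similarities by $f'_\emptyset=\mathrm{id}$ and $f'_{wi}(x)=f'_w(a_i+\lambda_{wi}\rho x)$. The ratio of $f'_w$ is
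\[
s_w=\rho^{|w|}\tau_w^{2/(n-2)}.
\]
Our singular set is the Cantor set $\Sing=\bigcap_k\bigcup_{|w|=k}f'_w(\overline B)$.

Fix a smooth cutoff $\chi$ equal to $1$ on $[0,\frac32]$ and supported in $[0,2)$. Let $\phi_w$ be the time-one map of the vector field
\[
\sum_i(\log\lambda_{wi})\,\chi(|x-a_i|/\rho)\,(x-a_i).
\]
It is the identity outside $r_0B$. Since $\lambda_{wi}\leq1$, it equals $x\mapsto a_i+\lambda_{wi}(x-a_i)$ on $B(a_i,\frac32\rho)$. Both $\phi_w$ and its inverse have Lipschitz constant at most $\exp(C\max_i|\log\lambda_{wi}|)$. Define
\[
F=f'_w\circ\phi_w\circ f_w^{-1}\ \text{ on }A_w,\qquad F=\mathrm{id}\ \text{ outside }B.
\]
On both sides of $\partial B_w$, near this sphere, $F=f'_w\circ f_w^{-1}$. Also $F(A_w)=f'_w(\overline B)\setminus\bigcup_if'_{wi}(B)$. Hence $F:\R^n\setminus E\to\R^n\setminus\Sing$ is a diffeomorphism. Let
\[
g=F_*\big(u^{4/(n-2)}\delta\big)\ \text{ off }\Sing,\qquad g=\delta\ \text{ on }\Sing.
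\]
By \eqref{eq:conformal}, $g$ is smooth and scalar flat off $\Sing$. At points of $A_w$, for $\xi\neq0$,
\begin{equation}\label{eq:distortion}
\frac{g(DF\xi,DF\xi)}{|DF\xi|^2}=\Big(\frac u{\tau_w}\Big)^{4/(n-2)}\frac{|\xi|^2}{|D\phi_w\,\xi|^2}.
\end{equation}
Outside $B$ we have $1\geq u\geq1-2^{n-2}\kappa\geq\frac12$. So by \eqref{eq:ratios}, $g$ is uniformly bilipschitz to $\delta$.

\begin{lemma}\label{lem:mink}
If $2<\alpha<n$ and $\sum_ws_w^{n-\alpha}<\infty$, where the sum is over all words, then $\Sing$ has zero $(n-\alpha)$-dimensional Minkowski content.
\end{lemma}
\begin{proof}
For $r<1$, consider the words $wi$ with $s_{wi}\leq r<s_w$. The balls $f'_{wi}(\overline B)$ cover $\Sing$, and by \eqref{eq:ratios} their radii are at least a fixed multiple of $r$. Their number is thus at most a fixed multiple of $r^{\alpha-n}\sum_{s_w\leq r}s_w^{n-\alpha}=o(r^{\alpha-n})$. Hence $|\T(\Sing,r)|=o(r^\alpha)$.
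\end{proof}

\begin{lemma}\label{lem:noapprox}
No sequence of smooth metrics $g_j$ on $\R^n$ with $R(g_j)\geq0$ converges to $g$ in $C^2_\loc(\R^n\setminus\Sing)$.
\end{lemma}
\begin{proof}
Suppose that $(g_j)$ is such a sequence. Outside $B$ we have $g=u^{4/(n-2)}\delta$. There the function $z=1/u-1$ is positive and $g$-harmonic, and $z=\kappa|x|^{2-n}+O(|x|^{1-n})$, with the corresponding expansions for derivatives. Fix $b>0$ so small that $\{z\leq4b\}$ lies outside $2B$ and contains no critical point of $z$. Using a fixed cutoff, let $\hat g_j$ equal $g$ on $\{z\leq2b\}$ and $g_j$ outside $\{z\leq3b\}$. Then $\hat g_j\to g$ in $C^2$ on the compact set $\{2b\leq z\leq4b\}$.

Choose a smooth $\beta\geq0$ with integral $1$ which is positive exactly on $(b,4b)$ and nonincreasing on $[2b,4b]$. Define $f$ by $f(0)=0$ and $f'(s)=\int_s^\infty\beta$. Then $f(s)=s$ for $s\leq b$, $f$ is constant for $s\geq4b$, and $0\leq f'\leq2b\beta$ on $[2b,4b]$. Let $\varphi=1+\frac12f(z)$, extended as a constant over $B$. Outside $B$,
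\[
2\Delta_{\hat g_j}\varphi=-\beta(z)|\nabla z|^2_{\hat g_j}+f'(z)\Delta_{\hat g_j}z.
\]
Here $\Delta_{\hat g_j}z$ vanishes on $\{z\leq2b\}$ and tends to zero uniformly on $\{2b\leq z\leq4b\}$. So for large $j$ we have $\Delta_{\hat g_j}\varphi\leq0$ everywhere, with a negative upper bound independent of $j$ on $\{2b\leq z\leq3b\}$. On this last set $R(\hat g_j)\to0$ uniformly, and elsewhere $R(\hat g_j)\geq0$. By \eqref{eq:conformal}, for large $j$ the smooth metric $\varphi^{4/(n-2)}\hat g_j$ on $\R^n$ has nonnegative scalar curvature. Near infinity it equals $(1-\frac12\U\mu)^{4/(n-2)}\delta$, so its ADM mass is $-\kappa<0$. But a complete asymptotically flat spin manifold with nonnegative integrable scalar curvature has nonnegative mass \cite{Wi,Ba}. This is a contradiction.
\end{proof}

\subsection{Two choices of configuration}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
By Lemmas \ref{lem:mink} and \ref{lem:noapprox}, the first assertion only requires a configuration with $\sum_ws_w^{n-\alpha}<\infty$.

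For small $\rho$, let $\{a_i\}$ be a maximal $5\rho$-separated subset of the sphere $\Sigma=\partial B(0,r_0/2)$. Then $c\rho^{1-n}\leq N\leq C\rho^{1-n}$. A ball of radius $r\geq\rho$ contains at most $C(r/\rho)^{n-1}$ of these points, so $I\leq C$. Also $\gamma\geq\frac12$, and \eqref{eq:kappa} gives $\kappa\geq c$.

Fix $w$ and let $v=(u\circ f_w)/\tau_w$. This function is continuous and subharmonic, vanishes on $E$, and is at most $1$ on $\overline B$. Let $m$ be its maximum on $\overline{\T(\Sigma,10\rho)}$. The minimum principle on $B(a_i,10\rho)\setminus E_i$ gives
\[
m-v\geq m\,(\U\mu_i-9^{2-n}\kappa)\quad\text{on }B(a_i,10\rho).
\]
On $\overline{B(a_i,5\rho)}$ we have $\U\mu_i\geq6^{2-n}\kappa$. These balls cover $\Sigma$, so $v\leq(1-c)m$ on $\Sigma$. Now use the maximum principle inside $\Sigma$, and compare with a radial harmonic function between $\Sigma$ and $\partial B$. This yields $v\leq(1-c)m+C\dist(\cdot,\Sigma)$ on $B$. Hence $m\leq(1-c)m+C\rho$, that is, $m\leq C\rho$. By \eqref{eq:boundary} on $\partial B_{wi}$, we get $\tau_{wi}\leq C\rho\tau_w$. Therefore $s_w\leq(C\rho^{n/(n-2)})^{|w|}$, and
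\[
\sum_{|w|=k}s_w^{n-\alpha}\leq\Big(C\rho^{\frac{n(n-\alpha)}{n-2}-(n-1)}\Big)^k.
\]
The exponent of $\rho$ is positive exactly when $\alpha<3-2/n$. Taking $\rho$ small proves the first assertion.

For the second assertion, fix $N=N(n)$ and points $a_i$ such that the closed balls of radius $2(2/N)^{1/(n-2)}$ about them are disjoint and lie in $r_0B$. For large $N$, points of a grid with spacing $cN^{-1/n}$ will do. Given a small $\gamma\in(0,\frac12)$, define $\rho$ by $N\rho^{n-2}=(1-\gamma)^{-1}$. Now $\rho\geq c$ and $I\leq C$, so $c\gamma\leq\kappa\leq C\gamma$. By \eqref{eq:mass},
\begin{equation}\label{eq:differences}
0\leq h_w-u\leq C\gamma\tau_w\ \text{ on }A_w,\qquad0\leq h_w-h_{wi}\leq C\gamma\tau_w\ \text{ on }B_{wi}.
\end{equation}
For small $\gamma$, \eqref{eq:differences}, \eqref{eq:harnack} and the choice of $r_0$ give
\[
\osc_{B_{wi}}\log h_{wi}\leq\tfrac12\osc_{B_w}\log h_w+C\gamma.
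\]
Since $h_\emptyset=1$, induction shows that $\osc_{B_w}\log h_w\leq C\gamma$ for all $w$. Together with \eqref{eq:differences}, this shows that \eqref{eq:ratios} holds with $c_*=1-C\gamma$. By \eqref{eq:distortion} and the bound for $u$ outside $B$,
\[
\|g-\delta\|_{L^\infty(\R^n)}\leq C\gamma.
\]

Choose any $j\neq i$. By the lower bound in \eqref{eq:mass}, on $B_{wi}$ we have
\[
h_w-h_{wi}\geq\U(\mu|_{E_{wj}})\geq c\gamma\tau_{wj}\geq c\gamma\tau_w.
\]
So $\tau_{wi}\leq(1-c\gamma)\tau_w$, and $\tau_w\leq e^{-c\gamma|w|}$. Using \eqref{eq:mass} once more,
\[
\sum_{|w|=k}s_w^{n-2}=\sum_{|w|=k}\rho^{(n-2)k}\tau_w^2\leq C_He^{-c\gamma k}\sum_{|w|=k}\frac{\mu(E_w)}\kappa=C_He^{-c\gamma k}.
\]
Since $s_w\geq e^{-C|w|}$, it follows that $\sum_{|w|=k}s_w^{n-\alpha}\leq C_He^{(C(\alpha-2)-c\gamma)k}$. This is summable in $k$ if $\gamma=C_3(\alpha-2)$ with $C_3(n)$ large. Such a $\gamma$ is admissible when $\alpha-2$ is small, and then $\|g-\delta\|_{L^\infty}\leq C(\alpha-2)$.
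\end{proof}

\begin{thebibliography}{99}
\bibitem{BH} C. B\"ar and B. Hanke, \emph{Boundary conditions for scalar curvature}, in Perspectives in Scalar Curvature, Vol. 2, World Scientific, 2023.
\bibitem{BP} P. Baras and M. Pierre, \emph{Probl\`emes paraboliques semi-lin\'eaires avec donn\'ees mesures}, Applicable Anal. 18 (1984).
\bibitem{Ba} R. Bartnik, \emph{The mass of an asymptotically flat manifold}, Comm. Pure Appl. Math. 39 (1986).
\bibitem{BZ} Y. Bi and J. Zhu, \emph{Positive scalar curvature obstructions via singular dimension descent}, arXiv:2606.20528.
\bibitem{BJ} H. Bray and J. Jauregui, \emph{A geometric theory of zero area singularities in general relativity}, Asian J. Math. 17 (2013).
\bibitem{BF} H. Brezis and A. Friedman, \emph{Nonlinear parabolic equations involving measures as initial conditions}, J. Math. Pures Appl. 62 (1983).
\bibitem{BG} P. Burkhardt-Guim, \emph{Smoothing $L^\infty$ Riemannian metrics with nonnegative scalar curvature outside of a singular set}, arXiv:2406.04564.
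\bibitem{CFZ} S. Cecchini, G. Frenck and R. Zeidler, \emph{Positive scalar curvature with point singularities}, arXiv:2407.20163.
\bibitem{EF} J. Ebert and G. Frenck, \emph{The Gromov--Lawson--Chernysh surgery theorem}, Bol. Soc. Mat. Mex. 27 (2021).
\bibitem{GV} F. Gehring and J. V\"ais\"al\"a, \emph{Hausdorff dimension and quasiconformal mappings}, J. London Math. Soc. (2) 6 (1973).
\bibitem{Ja} J. Jauregui, \emph{Invariants of the harmonic conformal class of an asymptotically flat manifold}, arXiv:1010.4268.
\bibitem{Ka} D. Kazaras, \emph{Desingularizing positive scalar curvature 4-manifolds}, arXiv:1905.05306.
\bibitem{KWW} M. Khuri, J. Wang and J. Wang, \emph{Riemannian positive mass theorem in all dimensions in the presence of low-codimension singularities}, arXiv:2606.23529.
\bibitem{KKM} B. Knaster, C. Kuratowski and S. Mazurkiewicz, \emph{Ein Beweis des Fixpunktsatzes f\"ur $n$-dimensionale Simplexe}, Fund. Math. 14 (1929).
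\bibitem{KL} H. Koch and T. Lamm, \emph{Geometric flows with rough initial data}, Asian J. Math. 16 (2012).
\bibitem{La} N. Landkof, \emph{Foundations of Modern Potential Theory}, Springer, 1972.
\bibitem{LT} M.-C. Lee and L.-F. Tam, \emph{Continuous metrics and a conjecture of Schoen}, arXiv:2111.05582.
\bibitem{LM} C. Li and C. Mantoulidis, \emph{Positive scalar curvature with skeleton singularities}, Math. Ann. 374 (2019).
\bibitem{LSW} W. Littman, G. Stampacchia and H. Weinberger, \emph{Regular points for elliptic equations with discontinuous coefficients}, Ann. Scuola Norm. Sup. Pisa (3) 17 (1963).
\bibitem{Mag} F. Maggi, \emph{Sets of Finite Perimeter and Geometric Variational Problems}, Cambridge Univ. Press, 2012.
\bibitem{MS} C. Mantoulidis and R. Schoen, \emph{On the Bartnik mass of apparent horizons}, Class. Quantum Grav. 32 (2015).
\bibitem{Mar} F. C. Marques, \emph{Deforming three-manifolds with positive scalar curvature}, Ann. of Math. 176 (2012).
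\bibitem{Si} L. Simon, \emph{Lectures on Geometric Measure Theory}, Australian National University, 1983.
\bibitem{Sm} S. Smale, \emph{Diffeomorphisms of the 2-sphere}, Proc. Amer. Math. Soc. 10 (1959).
\bibitem{WWX} J. Wang, J. Wang and Z. Xie, \emph{$L^\infty$-metrics on tori and Schoen's conjecture}, arXiv:2606.21325.
\bibitem{Wi} E. Witten, \emph{A new proof of the positive energy theorem}, Comm. Math. Phys. 80 (1981).
\end{thebibliography}

\end{document}
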